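# The Levi problem on complex surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a smoothly bounded, relatively compact pseudoconvex domain in any complex surface is holomorphically convex, unless its boundary is Levi-flat with dense leaves and an invariant transverse measure, as in Grauert's example. In particular, one strictly pseudoconvex boundary point suffices. We also classify all complex surfaces with a continuous plurisubharmonic exhaustion. As a consequence, the core of a hyperconvex surface is either the whole surface or a locally finite union of exceptional curves.

## 1. Introduction

The *core* of a complex manifold [HST] is the set of points near which no bounded plurisubharmonic (psh) function is strongly psh. The *minimal kernel* [ST] is defined in the same way with psh exhaustions. Both depend a priori on the regularity class used. Slodkowski [Sl] showed that the core of an unbounded strictly pseudoconvex domain in $\mathbb C^2$ can be a proper subset with interior points.

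Behind these notions lies the Levi problem: what prevents a pseudoconvex manifold from carrying strictly psh functions, and hence holomorphic ones? We identify the obstructions in dimension two.

A *surface* is a connected complex manifold of dimension two, not assumed Kähler. *Smooth* means $C^\infty$. A manifold is *1-convex* if it has a smooth exhaustion that is strictly psh outside a compact set. By Grauert [G1], it is then holomorphically convex, and is a proper modification of a Stein space at finitely many points.

**Theorem A.** *Let $\Omega$ be a relatively compact pseudoconvex domain with nonempty smooth boundary in a surface $M$. Then at least one of the following holds.*

1. *$\Omega$ is 1-convex.*
2. *$\partial\Omega$ is Levi-flat, and $\Omega$ has a proper holomorphic map onto an open Riemann surface.*
3. *$\partial\Omega$ is Levi-flat. On each of its components, all leaves of the Levi foliation are dense and there is a nonzero holonomy-invariant transverse measure.*

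*In particular, if $\partial\Omega$ has one strictly pseudoconvex point, then $\Omega$ is holomorphically convex, and is Stein if it contains no compact curve.*

**Theorem B.** *Let $X$ be a noncompact surface with a continuous psh exhaustion $\varphi$. Then exactly one of the following holds.*

- **(S)** *$X$ is a proper modification of a normal Stein surface.*
- **(F)** *$X$ has a proper holomorphic map onto an open Riemann surface.*
- **(G)** *$X$ is of Grauert type: $\mathcal O(X)=\mathbb C$, and $X$ has a smooth psh exhaustion for which every component of every regular level set is Levi-flat with all leaves dense.*

*Case (S) occurs if and only if the Monge–Ampère measure $(dd^c\varphi)^2$ is not zero.*

**Corollary C.** *In every class $C^k$, $0\le k\le\infty$, the minimal kernel of $X$ is the exceptional set in case (S), and is $X$ otherwise. If $X$ is hyperconvex (it has a bounded continuous psh exhaustion), the same holds for its core.*

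Thus Slodkowski's phenomenon cannot occur on a hyperconvex surface.

### Previous results

Diederich and Ohsawa [DO] proved the last assertion of Theorem A in 1982 for connected **real-analytic** boundaries. Canales González [CG] proved 1-convexity for the complement of a real-analytic Levi-flat hypersurface without invariant transverse measure in a compact surface. For smooth boundaries, Sibony [Sib] proved 1-convexity when $\partial\Omega$ supports no positive $dd^c$-closed current of bidimension $(1,1)$. Theorem A needs neither analyticity nor the absence of such currents.

Mongodi, Slodkowski and Tomassini [MST] proved the trichotomy of Theorem B, with further detail in case (G), for **real-analytic** $\varphi$. Brunella's example [Br] shows that such an exhaustion need not exist. The trichotomy was extended to subdomains of those surfaces [MS], and to smooth $\varphi$ when the minimal kernel is all of $X$ [MT].

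The recent preprint [R] announces that on a normal surface any psh exhaustion can be replaced by a smooth one. For continuous exhaustions of nonsingular surfaces this also follows from Theorem B. I claim no novelty for that consequence, and have not compared the methods.

### Scope

Case 3 of Theorem A occurs in Grauert's domains in tori. For connected boundaries, I do not prove that case 3 always excludes holomorphic convexity.

Both one-point criteria fail in dimension three (cf. [G2]). Over an elliptic curve, take the sum of a non-torsion unitary flat line bundle and a negative line bundle. The squared norm is a psh exhaustion, strictly psh on a dense open set. Yet the unit ball bundle contains a closed noncompact surface with only constant holomorphic functions.

### Sources of the methods

Section 2 is a boundary version of the Hodge index and duality arguments of Buchdahl [Bu] and Lamari [La]. Section 4 uses Sibony's Levi currents, and the link between Lyapunov exponents and convexity exploited in [CG]. Lemma 4.3 is an analogue of the entropy estimates of Deroin and Kleptsyn [DK]. Lemma 4.4 uses the Denjoy–Schwartz–Sacksteder distortion argument [Sa]. Compact boundary curves are treated with Ueda theory, following the strategy of [DO].

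## 2. An index inequality

Put $d^c=\frac i2(\bar\partial-\partial)$, and identify real $(1,1)$-forms with Hermitian forms. Fix any Hermitian metric $\omega$ and set
$$\Delta f=(dd^cf\wedge\omega)/\omega^2 .$$
This elliptic operator has no zeroth-order term. So the maximum principle and Hopf's lemma hold, and the Dirichlet problem is uniquely solvable.

A real $(1,1)$-form $\beta$ with $\beta\wedge\omega=0$ has eigenvalues $\pm t$, and $\beta\wedge\beta=-t^2\omega^2$. For such forms, $\|\beta\|^2:=-\int\beta\wedge\beta$ is therefore a squared $L^2$ norm.

**Lemma 2.1.** *Let $D$ be a relatively compact open set with smooth defining function $\rho$. Let $G$ be a smooth real $(1,1)$-form with compact support in $D$. Suppose that $u\in C^\infty(\overline D)$ is locally constant on $\partial D$ and $(dd^cu-G)\wedge\omega=0$. Write $du=s\,d\rho$ at points of $\partial D$. Then*
$$\|dd^cu-G\|^2+\int G\wedge G+\int_{\partial D}s^2\,d^c\rho\wedge dd^c\rho=2\int u\,dd^cG. \tag{2.1}$$

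*Proof.* Expand $\int(dd^cu-G)^2$. We have $\int dd^cu\wedge G=\int u\,dd^cG$. Since $d^cu=s\,d^c\rho$ on $\partial D$, Stokes' theorem gives $\int_D(dd^cu)^2=\int_{\partial D}s^2d^c\rho\wedge dd^c\rho$. ∎

The boundary measure $d^c\rho\wedge dd^c\rho$ is the Levi form times a positive volume form.

**Lemma 2.2.** *Let $\Omega$ be as in Theorem A.*

(a) *If $\partial\Omega$ is disconnected, it is Levi-flat. There is then a pluriharmonic $u\in C^\infty(\overline\Omega)$ mapping $\Omega$ properly onto $(0,1)$, with $du\ne0$ on $\partial\Omega$.*

(b) *If $\Omega$ carries a nonzero smooth closed $(1,1)$-form $G\ge0$ with compact support, then $\partial\Omega$ is Levi-flat and $\Omega$ has a smooth psh exhaustion.*

*Proof.* For (a), take $G=0$, with $u=0$ on one boundary component and $u=1$ on the others. For (b), take $u=0$ on $\partial\Omega$. In both cases the three terms on the left of (2.1) are nonnegative and sum to zero, and $s$ vanishes nowhere by Hopf's lemma. Hence $dd^cu=G$ and the Levi form vanishes. In (b), $-\log(-u)$ is the required exhaustion. ∎

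Until the end of Section 3, let $X,\varphi$ be as in Theorem B. A *basic domain* is a component $Y$ of a set $\{\varphi<c\}$. Every compact subset of $X$ lies in a basic domain.

**Lemma 2.3.** *Let $G$ be a smooth real $(1,1)$-form with compact support in a basic domain $Y$. There is a unique $u_G\in C^\infty(Y)$ tending to $0$ at $\partial Y$ with $(dd^cu_G-G)\wedge\omega=0$. It satisfies*
$$\|dd^cu_G-G\|^2+\int G\wedge G\le 2\int u_G\,dd^cG. \tag{2.2}$$
*In particular, if $dG=0$ and $G\wedge G=0$, then $dd^cu_G=G$.*

*Proof.* Uniqueness follows from the maximum principle. Assume $c=0$. Constants below do not depend on $\varepsilon$.

Choose a smooth $q\ge0$ near $\overline Y$ with $\Delta q=1$. Richberg's theorem, in the form [De, Lemma 2.15], gives smooth $\varphi_\varepsilon$ with $\varphi\le\varphi_\varepsilon\le\varphi+\varepsilon$ and $dd^c\varphi_\varepsilon\ge-\varepsilon\omega$. Put $\rho_\varepsilon=\varphi_\varepsilon+\varepsilon q+c_\varepsilon$, where $c_\varepsilon\in(\varepsilon,2\varepsilon)$ makes $0$ a regular value. Then
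$$\Delta\rho_\varepsilon\ge0,\qquad dd^c\rho_\varepsilon\ge-C\varepsilon\omega .$$
The sets $D_\varepsilon=Y\cap\{\rho_\varepsilon<0\}\Subset Y$ contain any given compact subset of $Y$ for small $\varepsilon$.

Solve the equation on $D_\varepsilon$ with zero boundary values, and call the solution $u_\varepsilon$. Comparison with $q$ gives $|u_\varepsilon|\le C$. Hence $|u_\varepsilon|\le-A\rho_\varepsilon$ on $\operatorname{supp}G$ for some constant $A$. By the maximum principle this holds on all of $D_\varepsilon$. Thus $|s|\le A$, and the boundary term in (2.1) is at least
$$-CA^2\varepsilon\int_{\partial D_\varepsilon}d^c\rho_\varepsilon\wedge\omega .$$
For a fixed cutoff $\chi\ge0$ equal to $1$ on $\overline Y$,
$$\int_{\partial D_\varepsilon}d^c\rho_\varepsilon\wedge\omega=\int_{D_\varepsilon}(dd^c\rho_\varepsilon\wedge\omega-\rho_\varepsilon\,dd^c\omega)\le\int\rho_\varepsilon\,dd^c(\chi\omega)+C\le C'.$$
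So the boundary term is at least $-C''\varepsilon$. By elliptic estimates, a sequence of the $u_\varepsilon$ converges in $C^\infty_{\rm loc}(Y)$ to a solution $u_G$ with $|u_G|\le-A\varphi$. Fatou's lemma gives (2.2). ∎

**Proposition 2.4.** *Let $Y$ be a basic domain and $U\Subset Y$ a nonempty open set. At least one of the following holds.*

(a) *There is a psh function $\psi$ on $U$ with $dd^c\psi\ge\omega$ as currents.*

(b) *There is a psh function $u<0$ on $Y$ that tends to $0$ at $\partial Y$ and is pluriharmonic outside $\overline U$.*

*Proof.* Consider the smooth $(1,1)$-forms $G\ge0$ with compact support in $U$ and $\int G\wedge\omega=1$. The functions $dd^cG/\omega^2$ form a convex subset of $C(\overline U)$.

Suppose its closure does not contain $0$. The Hahn–Banach theorem gives a real distribution $\psi$ on $U$ with $\langle\psi,dd^cG\rangle\ge1$ for all these $G$. This says that $dd^c\psi\ge\omega$, which is (a).

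Otherwise there are such forms $G_k$ with $dd^cG_k\to0$ uniformly. Put $u_k=u_{G_k}$. Let $\mathbf g\ge0$ be the Green function of $\Delta$ on a fixed smooth domain containing $\overline Y$. The maximum principle gives
$$0\ge u_k(x)\ge-\int\mathbf g(x,\cdot)\,G_k\wedge\omega .$$
So the $u_k$ are bounded in $L^1(Y)$, and uniformly bounded away from $\overline U$. Choose $t<c$ with $\overline U\subset\{\varphi<t\}$. Again by the maximum principle, $u_k\ge A(\varphi-c)$ on $Y\cap\{\varphi\ge t\}$, with $A$ independent of $k$.

Since $G_k\wedge G_k\ge0$, inequality (2.2) gives $\|dd^cu_k-G_k\|\to0$. Along a subsequence, $u_k\to u$ and $G_k\to T$ weakly, where $T\ge0$ has mass one and support in $\overline U$. Then $dd^cu=T$. Thus $u\le0$ is psh, is not identically zero, and tends to $0$ at $\partial Y$. This is (b). ∎

## 3. Proof of Theorem B and Corollary C

A *tube* is a connected open set $V$ with a proper pluriharmonic submersion $h_0:V\to I$ onto an open interval. Every compact component of a regular level of a pluriharmonic function has a tube neighbourhood. In particular, alternative (b) above produces a tube, by Sard's theorem.

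The fibres of a tube are compact, connected and Levi-flat. Their foliations are defined by the closed nonsingular form $d^ch_0$, whose group of periods $\Gamma\subset\mathbb R$ is nonzero. There are two possibilities.

- If $\Gamma$ is discrete, let $h_0^*$ be the multivalued conjugate of $h_0$. For a suitable $a>0$, the function $\exp a(h_0+ih_0^*)$ is a proper holomorphic submersion of $V$ onto a plane domain.
- If $\Gamma$ is dense, every leaf is dense in its fibre. A psh function attains its maximum on each fibre and is constant along the leaf through a maximum point. It is therefore constant on the fibre.

**Lemma 3.1.** *If a nonempty open set $V\subset X$ has a proper holomorphic submersion $F$ onto a plane domain $B$, then (F) holds.*

This is a form of a theorem of Nishino (see [MT]). We give a proof valid for continuous $\varphi$.

*Proof.* Shrink $B$ so that $V\Subset X$, and take a basic domain $Y\supset\overline V$. By Lemma 2.3, every compactly supported smooth 2-form $\beta$ on $B$ gives a function $u_\beta$ with $dd^cu_\beta=F^*\beta$. It depends linearly on $\beta$, which we allow to be complex.

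Fix a nonzero $\beta_0\ge0$ and put $u_0=u_{\beta_0}<0$. For a regular value $-\delta$ close to $0$, let $Y'$ be the component of $\{u_0<-\delta\}$ containing $\overline V$. Such domains $Y'$ exhaust $X$, and $\dim H^1(Y',\mathbb C)<\infty$.

Fix $a\in B$ and a cutoff $\chi$ on $B$ equal to $1$ near $a$. Let $g$ be a polynomial in $1/(\zeta-a)$ without constant term. Let $\beta$ be $dd^c(\chi g)$ on $B\setminus\{a\}$, extended by zero at $a$. Then
$$v=(\chi g)\circ F-u_\beta$$
satisfies $\partial\bar\partial v=0$ off $F^{-1}(a)$, and $\bar\partial v$ extends to a smooth closed form on $Y'$. For some $g\ne0$ this form is exact, say $\bar\partial v=dk$. Then $f=v-k$ is a nonconstant holomorphic map $Y'\to\mathbb P^1$, with poles exactly on $F^{-1}(a)$.

Both $f$ and $u_0$ are locally constant on the compact fibres of $F$, so $df\wedge\partial u_0=0$ on $V$. This form is holomorphic outside a compact subset of $V$. Every component of the complement of that subset in $Y'$ meets $V$, so the form vanishes identically. Hence $u_0$ is constant on each connected component of each fibre of $f$, and these components are compact.

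Stein factorization for maps with compact fibre components [Ca] gives a proper holomorphic map $Y'\to R'$, with connected fibres, onto a Riemann surface.

If $Y'\subset Y''$ are two such domains, a fibre of $Y'\to R'$ is open and closed in a fibre of $Y''\to R''$, hence equals it. So $R'$ embeds as an open subset of $R''$. Passing to the union gives (F). ∎

**Lemma 3.2.** *If $X$ contains a tube and (F) fails, then (G) holds.*

*Proof.* By Lemma 3.1, all tubes in $X$ have dense leaves. A holomorphic function is then constant on a real hypersurface, so $\mathcal O(X)=\mathbb C$.

Take a tube $(V,h_0)$ with $V\Subset X$. Put $G=\chi(h_0)\,dh_0\wedge d^ch_0$, where $\chi\ge0$ is smooth and its support is a compact interval in $I$. Let $K=\operatorname{supp}G$, and let $V_\pm$ be the two components of $V\setminus K$. A pluriharmonic function on $V_\pm$ is a function of $h_0$, hence an affine function of $h_0$.

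Exhaust $X$ by basic domains $\overline V\subset Y_1\Subset Y_2\Subset\cdots$. Lemma 2.3 gives $u_j<0$ on $Y_j$ with $dd^cu_j=G$ and zero boundary values.

Each component of $X\setminus K$, or of $Y_j\setminus K$, contains $V_+$ or $V_-$. Let $E$ be a component of $X\setminus K$ that is not relatively compact, say $E\supset V_+$. For large $j$ the set $E_j=E\cap Y_j$ is connected. The function $u_j$ is nonconstant on it, since $E\cap\partial Y_j\neq\emptyset$. So
$$u_j=a_j(h_0-b_j)\ \text{ on }V_+,\qquad a_j\ne0 .$$
After passing to a subsequence and possibly changing the sign of $h_0$, all $E_j$ are connected and all $a_j>0$.

It follows that $h_0|_{V_+}$ extends to a pluriharmonic function $h$ on $E$, with $h<b_j$ on $E_j$ and $h=b_j$ on $E\cap\partial Y_j$. The $b_j$ therefore increase to a limit $b\le\infty$. The maximum principle on $E_k\setminus\overline{Y_j}$, $k>j$, gives $h\ge b_j$ on $E\setminus Y_j$.

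Choose a smooth convex $\kappa$ on $(-\infty,b)$ that vanishes on $(-\infty,b_1]$ and tends to $\infty$ at $b$. Take $\kappa(h)$ on each such $E$ (there are at most two), and $0$ elsewhere. This is a smooth psh exhaustion. The components of its regular levels are fibres of tubes. ∎

The next lemma is a known form of the Kiselman–Demailly regularization [De]. We include a proof because our manifolds are not compact.

**Lemma 3.3.** *Suppose $dd^c\psi\ge\omega$ on $U$, and $U'\Subset U$. Then there is a continuous psh function $v:U'\to[-\infty,\infty)$ such that $dd^cv\ge\delta'\omega$ for some $\delta'>0$, and $\{v=-\infty\}$ is analytic of dimension at most one.*

*Proof.* Take finitely many coordinate balls $B_j'\Subset B_j$, relatively compact in charts of $U$, with the $B_j'$ covering $\overline{U'}$. Choose $\delta>0$ so that $\psi-2\delta|z|^2$ is psh near each $\overline{B_j}$. Let $M_j(x,r)$ be the supremum of $\psi$ on the ball of radius $r$ about $x$ in chart $j$. For small fixed $r_0$ and for $c>0$, set
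$$v_j(x)=\inf_{0<r<r_0}\big(M_j(x,r)+2\delta r^2-c\log r\big).$$
Since $2|z+w|^2-|z|^2+2|w|^2=|z+2w|^2$, the function $\psi(z+w)-\delta|z|^2+2\delta|w|^2$ is psh in $(z,w)$. Kiselman's minimum principle [Ki] then shows that $v_j-\delta|z|^2$ is psh.

By Siu's theorem [S1], the upper level sets of the Lelong number $\nu(\psi,\cdot)$ are analytic. In particular $\nu$ takes only countably many values, and we choose $c$ outside them. The function $M_j$ is continuous and convex in $\log r$, with limiting slope $\nu(\psi,x)$. So $v_j=-\infty$ on $\{\nu\ge c\}$, and $v_j$ is finite and continuous elsewhere.

Small balls in different charts are comparable by a fixed factor $A>1$. Hence $v_j\le v_k+c\log A$ on overlaps. Choose smooth $\chi_j\le0$, equal to $0$ on $B_j'$ and to $-1$ near $\partial B_j$. For small $c$, the function
$$v(x)=\max_{B_j\ni x}\big(v_j(x)+2c(\log A)\chi_j(x)\big)$$
has the required properties. ∎

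**Lemma 3.4.** *If alternative (a) of Proposition 2.4 holds for every $U\Subset X$, then (S) holds.*

*Proof.* Write $X_t=\{\varphi<t\}$. Fix $b$, take $v$ from Lemma 3.3 on some $U'\supset\{\varphi\le b\}$, and let $Z=\{v=-\infty\}$. Every irreducible compact curve lies in a level of $\varphi$. Those in $X_b$ lie in $Z$, so there are finitely many of them. Thus the values of $\varphi$ on compact curves form a closed discrete set.

Let $t<b$ lie outside this set. Choose a shell $\Sigma=\{|\varphi-t|\le\varepsilon\}\subset X_b$ that meets no compact curve. The irreducible components of $Z$ other than compact curves form a Stein subvariety. By [S2] it has a Stein neighbourhood $W$, which carries a smooth strictly psh function $p$. Let $W'$ be a smaller neighbourhood whose closure in $U'$ lies in $W$.

The function $v$ is bounded below on $\Sigma\cap\partial W'$. Replace it on $W'$ by $\max(v,p-C)$, with $C$ large. This gives a finite continuous strongly psh function in the interior of $\Sigma$. Cut it off, add $-\log(t-\varphi)$ and apply Richberg's theorem [Ri]. We find that the components of $X_t$ are 1-convex.

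Consequently each connected component of the union of all compact curves can be contracted. We obtain a proper modification $\pi:X\to X'$, with $X'$ normal and $\pi(X_t)$ Stein for all such $t$. The function $\varphi$ descends to a continuous function on $X'$, which is psh by the disc criterion [FN, Theorem 5.3.1]. Sublevel sets of continuous psh functions on Stein spaces are Runge [Na]. So $X'$ is an increasing union of Stein open sets, each Runge in the next, and is Stein. ∎

*Proof of Theorem B.* If (S) fails, Lemma 3.4 and Proposition 2.4 give a tube, and then (F) or (G) holds. The cases are exclusive, since the maximal rank of a holomorphic map $X\to\mathbb C^2$ is respectively $2$, $1$ and $0$.

For the last assertion we use the following observation. Let $p<0$ be continuous and psh on a basic domain $Y$, with zero boundary values and $(dd^cp)^2=0$. Then every continuous psh function $v$ on $X$ has $(dd^cv)^2=0$ on $Y$.

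Indeed, we may assume $v\le-1$ on $Y$. The function $\max(v,Ap)$ equals $Ap$ near $\partial Y$, so its total Monge–Ampère mass is zero by Stokes' theorem. For large $A$ it equals $v$ on any given compact subset of $Y$.

If (S) fails, apply this to $p=u_G$, where $G=\chi(h_0)dh_0\wedge d^ch_0$ comes from a tube. We obtain
$$(dd^cv)^2=0\quad\text{for every continuous psh function }v\text{ on }X. \tag{3.1}$$
Conversely, if $(dd^c\varphi)^2=0$, the choice $p=\varphi-c$ gives (3.1), which is false in case (S). ∎

*Proof of Corollary C.* Outside case (S), (3.1) shows that no continuous psh function on $X$ is strongly psh anywhere.

In case (S), no psh function is strongly psh at a point of a compact curve. A smooth strictly psh exhaustion $p$ of $X'$ pulls back to an exhaustion that is strictly psh off the exceptional set. This determines the minimal kernel.

Suppose also that $\varphi_0<0$ is a bounded continuous psh exhaustion. It descends to $X'$. Given $\delta>0$, take $\max(p-C,A\varphi_0)$ on $\{\varphi_0<-\delta\}$ and $A\varphi_0$ elsewhere. For suitable $A$ and $C$, this function is bounded, continuous and psh, and equals $p-C$ on $\{\varphi_0<-2\delta\}$. A convergent positive combination of these functions, with $\delta\to0$, is bounded and strongly psh on $X'$. Smooth it by [Ri] and pull it back. ∎

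## 4. Proof of Theorem A

Write $N=\partial\Omega$. Suppose first that a nonempty open subset of $\Omega$ has a proper holomorphic submersion onto a plane domain. Pulling back a bump form and applying Lemmas 2.2(b) and 3.1 gives case 2. So we assume:

$(*)$ *No nonempty open subset of $\Omega$ has a proper holomorphic submersion onto a plane domain.*

If $N$ is disconnected, take $u$ from Lemma 2.2(a). Each boundary component has a collar that is a tube. By $(*)$, the periods of $d^cu$ on that component are dense. The closed form $d^cu$ defines the foliation and an invariant transverse measure, so case 3 holds.

From now on **$N$ is connected and case 3 fails**. We prove that $\Omega$ is 1-convex.

### 4.1. A curvature function on the boundary

Let $\rho$ be a defining function, $\tau=-\log(-\rho)$, and $H=dd^c\rho$. Near $N$, let $L$ be a unit $(1,0)$-vector with $\partial\rho(L)=0$, defined up to phase. Let $Z\perp L$ be the $(1,0)$-vector with $\partial\rho(Z)=1$, and put $n=(Z+\bar Z)/2$. Define
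$$\lambda=H(L,L),\qquad \Theta=-n\lambda-|H(L,Z)|^2,\qquad Pf=dd^cf(L,L).$$
Let $W=N\cap\{\lambda=0\}$ be the set of weakly pseudoconvex points. On a complex curve in $N$, the operator $P$ is the Laplacian $dd^c/\omega$ of that curve.

Consider the point with $\rho=-\delta$ on the $n$-trajectory of $p\in N$, and the vector $v=aL+\delta bZ$ there. We have $dd^c\tau=H/\delta+i\partial\rho\wedge\bar\partial\rho/\delta^2$. Expanding $\lambda$ along the trajectory gives, uniformly in $p$,
$$dd^c\tau(v,v)=|a|^2\Big(\frac{\lambda(p)}\delta+\Theta(p)\Big)+|b+aH_p(L,Z)|^2+O(\delta)(|a|^2+|b|^2). \tag{4.1}$$

**Lemma 4.1.** *Let $f$ be smooth and $\chi$ continuous on $M$, with $\Theta+Pf+\chi>0$ on $W$. Then $dd^c(\tau+f)+\chi\omega>0$ on $\Omega$ near $N$.*

*Proof.* The two extra terms add $|a|^2(Pf+\chi)(p)+o(1)(|a|^2+|b|^2)$ to (4.1). Since $\lambda\ge0$ on the compact set $N$, the function $\lambda/\delta+\Theta+Pf+\chi$ has a positive lower bound on $N$, uniform for small $\delta$. ∎

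Let $\alpha=d^c\rho|_N$. Its kernel is the field of complex tangent planes of $N$.

**Lemma 4.2.** *Let $(z,w)$ be holomorphic coordinates with $\{w=0\}\subset N$. Write $\rho=\operatorname{Re}(a(z)w)+O(|w|^2)$. Then $\theta=\arg a$ is harmonic. After a holomorphic change of $w$, we may therefore assume $a=e^{g}$ with $g$ real. Then, at points of the disc,*
$$\Theta=-Pg,\qquad d\alpha=dg\wedge\alpha. \tag{4.2}$$

*Proof.* Use the defining function $r=2\rho/|a|=e^{i\theta}w+e^{-i\theta}\bar w+O(|w|^2)$. At the boundary points $w=iye^{-i\theta}+O(y^2)$,
$$r_z=-2y\theta_z+O(y^2),\qquad r_{z\bar z}=-2y\theta_{z\bar z}+O(y^2),\qquad r_{z\bar w}r_w=-i\theta_z+O(y).$$
Hence the Levi form is
$$r_{z\bar z}|r_w|^2-2\operatorname{Re}(r_{z\bar w}r_wr_{\bar z})+r_{w\bar w}|r_z|^2=-2y\theta_{z\bar z}+O(y^2).$$
It is nonnegative for both signs of $y$, so $\theta_{z\bar z}=0$.

Now write $\rho=e^{g(z)}\rho_0$, with $\rho_0=\operatorname{Re}w+O(|w|^2)$. In (4.1), take $p$ on the disc and $v=L+\delta bZ$. Then $w$ and $dw(v)$ are $O(\delta)$, so $dd^c\rho_0(v,v)=O(\delta^2)$. From $\tau=-g-\log(-\rho_0)$ we get
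$$dd^c\tau(v,v)\longrightarrow-Pg+|b+Lg|^2\qquad(\delta\to0).$$
Compare with (4.1), where $\lambda(p)=0$, and minimize over $b$. This gives $\Theta=-Pg$.

Finally, $d\alpha=dg\wedge\alpha+e^gdd^c\rho_0|_N$. On the disc, $dd^c\rho_0$ is a multiple of $i\,dw\wedge d\bar w$, which vanishes on $TN$. ∎

Fix a smooth vector field $R$ on $N$ with $\alpha(R)=1$, and let $\Phi_r$ be its flow. By (4.2), on each complex curve in $N$ the form $dg$ is the restriction of the global smooth form $-\iota_Rd\alpha$. In particular,
$$\int_C\Theta\,\omega=0\quad\text{for every smooth compact complex curve }C\subset N. \tag{4.3}$$

### 4.2. Harmonic measures

Let $\mathcal H$ be the compact convex set, possibly empty, of probability measures $\mu$ on $W$ with $\int Pf\,d\mu=0$ for all $f\in C^\infty(M)$. These are the trace measures of the Levi currents of [Sib]. We recall their structure. Fix $\mu\in\mathcal H$, with support $\Lambda$.

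*The support is laminated.* If $f$ is smooth and $f|_\Lambda$ has a local maximum at $p$, then $Pf(p)\le0$. Otherwise, perturb $f$ to make the maximum strict. Test $\mu$ against a cutoff of $\kappa(f)$, where $\kappa$ is convex and increasing and vanishes exactly on $(-\infty,f(p)-\varepsilon]$. The integral is positive, a contradiction.

Applying this to $e^{Af}$, with $A\to\infty$, gives $Lf(p)=0$. Bony's theorem [Bo] says that a smooth vector field annihilating all exterior normals of a closed set has a flow preserving that set. So $\Lambda$ is invariant under the flows of a local frame $X_1,X_2$ of $\ker\alpha$.

At points of $W$, the form $d\alpha$ vanishes on $\ker\alpha$. Hence these flows preserve $\ker\alpha$ along $\Lambda$. The surfaces $\exp(s_1X_1)\exp(s_2X_2)p$, for $p\in\Lambda$, are therefore complex curves.

Thus $\Lambda$ is covered by smooth charts $(z,a)\in D\times I$ of $N$, called *boxes*, in which $\Lambda=D\times K$. The *plaques* $D\times\{a\}$, $a\in K$, are complex curves. We choose the boxes so that $R$ is a positive multiple of $\partial_a$. We use finitely many boxes, each relatively compact in a larger one.

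*Disintegration.* Testing against products $f_1(z)f_2(a)$ and using Weyl's lemma gives, in a box,
$$\mu=\int h_a\,\omega|_{D\times\{a\}}\,d\nu(a).$$
Here $h_a>0$ is harmonic on its plaque and $h_a(0)=1$. By Harnack's inequality, the functions $\log h_a$ are uniformly bounded in $C^2$.

The measure $h_a(z)\,d\nu(a)$ on a transversal $\{z\}\times I$ does not depend on the box. For $x\in\Lambda$, let $\nu_x$ be this measure in the parameter $r\mapsto\Phi_r(x)$, for small $|r|$.

A partition of unity and integration by parts on plaques give two facts.

- $\int Pf\,d\mu=0$ for every Borel function $f$ on $\Lambda$ with bounded leafwise $C^2$ norm.
- If $\mu$ is extreme in $\mathcal H$, it is *ergodic*: a bounded function that is constant on almost every plaque is constant almost everywhere. Indeed, multiplication by such a function preserves the equations defining $\mathcal H$.

**Lemma 4.3.** *If $\mu$ is extreme, there is a constant $\sigma\ge0$ with*
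$$\int|L\log h|^2\,d\mu=\sigma\int\Theta\,d\mu .$$
*Hence if $\int\Theta\,d\mu\le0$, then $h_a\equiv1$ for almost all $a$, and $\nu$ is holonomy invariant.*

*Proof.* Fix a cutoff $\zeta\ge0$ on $\mathbb R$, with small support and equal to $1$ near $0$. For $x\in\Lambda$ put
$$m(x,t)=\int\frac{\zeta(r)}{1+e^{2t}r^2}\,d\nu_x(r),\qquad \ell=\log m .$$
Since $\Lambda=\operatorname{supp}\mu$ is compact, $ce^{-2t}\le m\le C$ for $t\ge0$, with $c>0$.

*Step 1: local form.* In a box, the flow time from $(z,a)$ to $(z,b)$ is $r=(b-a)e^{\gamma(z,a,b)}$. Here $\gamma$ is smooth and $e^{\gamma(z,a,a)}=\alpha(\partial_a)$.

Fix $a\in K$. On its plaque take $g$ as in (4.2), with the additive constant fixed by $g(0)=\gamma(0,a,a)$. These functions $g$ are uniformly bounded in $C^2$.

If $a$ is not isolated in $K$, the $dz,d\bar z$-components of $\alpha$ vanish on this plaque together with their $a$-derivatives. Then (4.2) gives $g=\gamma(\cdot,a,a)$. So in all cases the functions $e_b=\gamma(\cdot,a,b)-g$ are bounded in $C^2$, and tend to $0$ in $C^2$ as $b\to a$ in $K\setminus\{a\}$.

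Put $\tilde m(z,s)=m((z,a),s-g(z))$ and $\tilde\ell=\log\tilde m$. Then
$$\tilde m(z,s)=\int\zeta(r)\,k\,h_b(z)\,d\nu(b),\qquad k=\frac1{1+e^{2s+2e_b(z)}(b-a)^2}.$$
The first and second derivatives of $k$ in $(z,s)$ are $O(k)$. The derivatives of $\zeta(r)$ are supported where $k=O(e^{-2s})$. Hence the first and second derivatives of $\tilde\ell$ are uniformly bounded for $s$ bounded below.

Moreover, the first and second $z$-derivatives of $k$ are at most $\epsilon(b)k$ in size. Here $\epsilon$ is bounded, $\epsilon(a)=0$, and $\epsilon(b)\to0$ as $b\to a$ in $K$.

*Step 2: the limit $s\to\infty$.* By the differentiation theorems for measures on $\mathbb R$, $\nu$-almost every $a$ has two properties:

- $\liminf_{r\to0}\nu([a-r,a+r])/r>0$;
- $a$ is a $\nu$-Lebesgue point of the bounded map $b\mapsto h_b\in C^2(\overline D)$.

The first gives $e^{2s}\tilde m\to\infty$. So the terms involving derivatives of $\zeta$ are $o(\tilde m)$, and the probability measures proportional to $\zeta k\,d\nu$ concentrate at $a$.

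The kernel $k$ is uniformly comparable to a decreasing function of $|b-a|$. So the second property shows that the average of $\|h_b-h_a\|_{C^2}$ for these measures tends to $0$. Consequently, with $P_z$ acting at fixed $s$,
$$P_z\tilde\ell(z,s)\longrightarrow P\log h_a=-|L\log h_a|^2 , \tag{4.4}$$
and the convergence is bounded.

*Step 3: averaging over scales.* We have $\ell((z,a),t)=\tilde\ell(z,t+g(z))$ and $Pg=-\Theta$. The chain rule gives
$$P\ell=P_z\tilde\ell-\Theta\,\partial_t\ell+\partial_tB,\qquad B=2\operatorname{Re}\big(L_z\tilde\ell\;\overline{Lg}\big)+|Lg|^2\,\partial_s\tilde\ell ,$$
and $B$ is bounded. Average over $t\in[0,S]$ and integrate against $\mu$. The left side gives $0$. With $\sigma_S=-\ell(\cdot,S)/S$, formula (4.4) yields
$$\int|L\log h|^2\,d\mu=\lim_{S\to\infty}\int\sigma_S\,\Theta\,d\mu .$$
Now $-C/S\le\sigma_S\le2+C/S$, and the leafwise gradient of $\sigma_S$ is $O(1/S)$. Any weak limit $\sigma$ in $L^2(\mu)$ is therefore bounded, nonnegative, and constant on almost every plaque. By ergodicity it is constant. ∎

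**Lemma 4.4.** *If $\mu\in\mathcal H$ is extreme and $\int\Theta\,d\mu\le0$, then $\mu$ is the normalized area measure of a smooth compact complex curve in $N$.*

*Proof.* By Lemma 4.3, $\nu$ is holonomy invariant. If it has an atom, all plaques of the corresponding leaf have the same positive mass. There are then finitely many of them, so the leaf is compact. By ergodicity it carries $\mu$.

Suppose that $\nu$ has no atoms. We derive a contradiction in three steps.

*Step 1: $\Lambda$ contains no compact leaf.* Let $C$ be one. On at least one side of $C$, say the positive side, $\nu_x((0,r))>0$ for all $r>0$. This holds at one point $x\in C$, and hence by holonomy at all of them.

Fix a small $r_0$ and take $0<\varepsilon<\inf_{x\in C}\nu_x((0,r_0))$. By invariance, the set
$$\{\Phi_r(x)\in\Lambda:\ x\in C,\ 0<r<r_0,\ \nu_x((0,r))<\varepsilon\}$$
is a union of leaves. Its measure is positive and tends to $0$ with $\varepsilon$. This contradicts ergodicity.

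*Step 2: $\Lambda\ne N$.* Otherwise $N$ is Levi-flat and $\nu$ has full support. Since case 3 fails, some leaf has closure $\Lambda_0\ne N$.

Consider the points outside $\Lambda_0$ that are joined to $\Lambda_0$ by an $R$-segment of transverse measure less than $\varepsilon$. For small $\varepsilon$ these segments are short, so these points form a nonempty open union of leaves. The sets decrease to the empty set as $\varepsilon\to0$. This again contradicts ergodicity.

*Step 3: distortion.* Since $N$ is connected, $\Lambda$ is not open. So in some box a point $p\in K$ is an endpoint, say the left one, of a complementary interval of $K$. Its leaf is noncompact, so its holonomy orbit $O$ in our finitely many transversals is infinite.

Each $q\in O$ is the left endpoint of a complementary interval. Let $\operatorname{gap}(q)$ be the length of that interval, truncated at a small fixed constant. Then $\sum_{q\in O}\operatorname{gap}(q)<\infty$.

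The holonomy is generated by finitely many smooth increasing diffeomorphisms $f$ between intervals, obtained by restricting changes of boxes to transversals. They preserve the sets $K$ and the measures $\nu$. By compactness, we may assume that each step $q\mapsto f(q)$ uses a map defined on a neighbourhood of $q$ of fixed size, on which $\log f'$ is uniformly bounded and Lipschitz. Then
$$\Big|\log\frac{\operatorname{gap}(f(q))}{f'(q)\operatorname{gap}(q)}\Big|\le C\operatorname{gap}(q).$$
For small gaps this follows from the mean value theorem. For the others it holds after enlarging $C$.

Join $p$ to any $q\in O$ by a chain of distinct points $p=q_0,\dots,q_l=q$, and let $f_i$ be the successive compositions. Summing the last inequality gives $f_i'(p)\le C_1\operatorname{gap}(q_i)$. Hence $\sum_if_i'(p)\le C_2$, with constants independent of the chain.

Let $J=(p-\delta,p+\delta)$. We claim that for a small $\delta$, independent of the chain, each $f_i$ is defined on $J$ and satisfies $f_i'\le2f_i'(p)$ there. If this holds for $i\le j$, then $\sum_{i\le j}|f_i(J)|\le4\delta C_2$. So $f_{j+1}$ is defined on $J$, and its distortion is at most $e^{4CC_2\delta}\le2$. This proves the claim.

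Thus $f_l(J)$ has length at most $4\delta C_1\operatorname{gap}(q)$ and measure $\nu(J)>0$. Since $O$ is infinite, these lengths can be arbitrarily small. So $\nu$ has an atom, a contradiction. ∎

### 4.3. Compact curves in the boundary

A *boundary curve* is a smooth connected compact complex curve in $N$. Boundary curves are integral surfaces of $\ker\alpha$, so distinct ones are disjoint.

We use the following consequence of Ueda's Theorems 1 and 3 in [Ue]. *If a smooth compact curve $C$ in a surface has holomorphically trivial normal bundle, then one of the following holds.*

- *(Finite type.) A punctured neighbourhood of $C$ carries a smooth strictly psh function tending to $+\infty$ at $C$.*
- *(Infinite type.) $C$ is the divisor of a holomorphic function on a neighbourhood.*

**Lemma 4.5.** *For every boundary curve $C$ there are an open neighbourhood $U_C\subset M$ of $C$ and a smooth function $\Psi_C\ge0$ on $\overline\Omega\setminus C$ with*
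$$dd^c\Psi_C\ge0\ \text{ on }\overline\Omega\setminus C,\qquad dd^c\Psi_C\ge\omega\ \text{ on }(U_C\cap\overline\Omega)\setminus C.$$
*No other boundary curve meets $U_C$.*

*Proof.* It suffices to find a smooth strictly psh function $\psi$ on $\overline\Omega\setminus C$ near $C$ that tends to $+\infty$ at $C$. We then take $\Psi_C=\kappa(\psi)$, extended by zero, where $\kappa$ is convex, vanishes below a large constant and grows fast enough. For another boundary curve $C'$ we have $\int_{C'}dd^c\Psi_C=0$, so $C'\cap U_C=\emptyset$.

The conormal bundle of $C$ has the nowhere vanishing smooth section $\partial\rho$. So it has degree zero and is unitary flat. Choose charts $(z_j,w_j)$ with $C=\{w_j=0\}$ such that each $w_j/w_k$ is a constant of modulus one on $C$. Write $\rho=\operatorname{Re}(a_jw_j)+O(|w_j|^2)$. By Lemma 4.2, the functions $\theta_j=\arg a_j$ are harmonic. They differ by constants, so $\eta=d\theta_j$ is a global harmonic 1-form on $C$.

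*Case $\eta=0$.* Rotate the $w_j$ so that $a_j>0$. Then $w_j/w_k=1$ on $C$, and the normal bundle is trivial. In finite type, Ueda's theorem provides $\psi$.

In infinite type, let $w$ be a holomorphic function with divisor $C$. The quotients $w/w_j$ define a holomorphic function on $C$, so we may assume they equal $1$ there. For small $s>0$, the compact fibres $\{w=\zeta\}$ with $\zeta$ near $-s$ then lie in $\Omega$. This contradicts $(*)$.

*Case $\eta\ne0$.* Put
$$s_j=-\log|w_j|,\qquad y_j=\arg(-e^{i\theta_j}w_j).$$
On $\overline\Omega\setminus C$ near $C$ we have $|y_j|<2$, and both functions are pluriharmonic. The differences $s_j-s_k$ and $y_j-y_k$ extend smoothly across $C$ and vanish on it. Glue by a partition of unity to obtain functions $s$ and $y$.

The form $\eta$ has finitely many zeros. Choose a smooth function $k$ near $C$ whose restriction to $C$ is strictly subharmonic near these zeros. Set
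$$\psi=\exp(s+y^2+\varepsilon k).$$
Clearly $\psi\to\infty$ at $C$.

In a chart, write $v=\xi\,\partial_z+\zeta\,w\partial_w$. In this frame, a smooth function vanishing on $C$ has gradient and complex Hessian $O(|w|)$. Hence
$$\psi^{-1}dd^c\psi(v,v)=Q_\varepsilon(\xi,\zeta)+O(|w|)(|\xi|^2+|\zeta|^2),$$
where, with $u=\theta_z\xi+\zeta/(2i)$,
$$Q_\varepsilon=2|u|^2+\varepsilon k_{z\bar z}|\xi|^2+\big|-\zeta/2+2yu+\varepsilon k_z\xi\big|^2 .$$
The form $Q_0$ is nonnegative. It vanishes on a nonzero vector only if $\zeta=0$ and $\theta_z=0$. On such a vector, $\partial_\varepsilon Q_\varepsilon|_{\varepsilon=0}=k_{z\bar z}|\xi|^2>0$. By compactness of $C\times\{|y|\le2\}$, the form $Q_\varepsilon$ is uniformly positive definite for a small fixed $\varepsilon>0$. So $\psi$ is strictly psh near $C$. ∎

### 4.4. Conclusion

*There are finitely many boundary curves.* Suppose there are infinitely many. Their normalized area measures lie in $\mathcal H$. Let $\mu$ be a weak limit of a sequence of distinct ones. By (4.3), $\int\Theta\,d\mu=0$. By Lemma 4.5, $\mu$ is supported in the compact set $W_0=W\setminus\bigcup_CU_C$.

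The measures in $\mathcal H$ supported in $W_0$ form a closed face of $\mathcal H$. On this face, $\int\Theta$ attains its minimum at an extreme point, and the minimum is at most $0$. Lemma 4.4 then gives a boundary curve inside $W_0$, which is impossible.

*Construction of the exhaustion.* Choose a continuous $\chi:M\to[0,1]$, supported in $\bigcup_CU_C$ and equal to $1$ on the boundary curves. By Lemma 4.4 and (4.3),
$$\int(\Theta+\chi)\,d\mu>0$$
for every extreme $\mu\in\mathcal H$, and hence for every $\mu\in\mathcal H$.

It follows that $\Theta+\chi+Pf>0$ on $W$ for some $f\in C^\infty(M)$. Otherwise the Hahn–Banach theorem would separate the affine space $\Theta+\chi+P(C^\infty(M))$ from the open cone of positive functions in $C(W)$. This would give $\mu\in\mathcal H$ with $\int(\Theta+\chi)\,d\mu\le0$.

Since $dd^c\sum_C\Psi_C\ge\chi\omega$ on $\Omega$, Lemma 4.1 shows that the smooth exhaustion
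$$\tau+f+\sum_C\Psi_C$$
is strictly psh outside a compact subset of $\Omega$. Hence $\Omega$ is 1-convex, and Theorem A is proved. ∎
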